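\documentclass[11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Lie}{\mathfrak{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\TV}{\mathrm{TV}}

\title{Steady States for Strongly Pinned Oscillator Networks on Every Connected Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oscillator networks are diffusions on graphs that model heat conduction.
Each vertex carries a particle in a \emph{pinning} potential, each edge carries a spring, and some vertices are attached to heat baths.
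When the temperatures differ, even the existence of an invariant probability measure, called a \emph{steady state}, is unclear.
The existence theorem of Cuneo, Eckmann, Hairer, and Rey-Bellet needs springs that are at least as stiff as the pinning, and baths that control the graph.
The first condition excludes the standard $\phi^4$ model, and the second excludes many placements of the baths.

We remove both conditions for harmonic springs and polynomial pinning of any even degree $2s\ge4$.
Our main result is that a steady state exists on \emph{every} finite connected graph, for every non-empty set of baths and all positive temperatures.
Each steady state integrates $e^{\beta H}$ for all $\beta<1/T_{\max}$, where $H$ is the energy.
If the baths control the graph, then the steady state is unique and is approached at a stretched-exponential rate.
Without this condition, uniqueness can fail.

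The obstacle specific to networks is that several fast oscillators can interfere destructively, so that friction does not act on them.
We construct a \emph{potential} to which friction contributes a non-positive drift, up to negligible errors.
We then show that a lower-order term, caused by the noise, is strictly negative and unaffected by interference.
\end{abstract}

\section{Introduction}

Non-equilibrium statistical mechanics studies Hamiltonian systems in which noise and friction act on only a few particles.
Examples are chains of oscillators~\cite{EPR99,EH00,RT02}, chains of rotors~\cite{CEP15,CE16}, and oscillator networks on general graphs~\cite{CEHR18}.
They serve as microscopic models for the transport of heat~\cite{BLR00}.

In an oscillator network, a particle is held near its rest position by a pinning potential, and it is joined to its neighbors by springs.
A heat bath adds friction and white noise to one particle.
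If all baths have the same temperature, then the Gibbs measure is invariant.
Otherwise, no formula is available, and one first has to show that the energy does not escape to infinity.
The stationary heat flux and temperature profile are not defined before this is done.

Existence is known when the springs grow at least as fast as the pinning and the baths satisfy a combinatorial controllability condition~\cite{CEHR18}.
We consider the opposite regime of \emph{strong pinning}, whose basic example is the $\phi^4$ model with quartic pinning and harmonic springs.
Hairer and Mattingly~\cite{HM09} singled out existence in this regime as an open problem and solved it for the path with three vertices.
It is recorded as open beyond this case in~\cite{CEHR18}; see also the recent review~\cite{GLM26}.

There are two difficulties.
First, an energetic particle oscillates so quickly that it almost decouples from its neighbors, and only a tiny signal reaches the baths.
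Second, on a general graph, the signals of several such particles can cancel.
We call such states \emph{dark}.
In a dark state of arbitrarily large energy, friction may remove no energy at all.
Thus, a proof for all graphs cannot rest on a lower bound for the dissipation of the noise-free dynamics.

\paragraph{Our Contribution}
We settle the existence problem for harmonic springs and polynomial strong pinning on all finite connected graphs.

\textbf{Existence on every graph.}
A steady state exists for every placement of the baths, all positive spring constants, and all positive temperatures (Theorem~\ref{thm:main}).
We assume neither controllability nor generic parameters.
We obtain the same exponential moments that are known for stiff springs, as well as a polynomial bound on the time needed to lose a large amount of energy.

\textbf{Convergence.}
Under the controllability condition of~\cite{CEHR18}, the steady state is unique, and the process converges to it at a stretched-exponential rate (Theorem~\ref{thm:rate}).
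This covers, for example, boxes in $\mathbb{Z}^d$ with baths on two opposite faces, and trees with baths at their leaves.

\textbf{Finding a suitable potential.}
Our strategy resembles the one that Klodt and Krejca~\cite{KK26} use for competing infections.
They start with a Lyapunov function of the noise-free dynamics and locate the set on which its derivative vanishes.
They then modify the function so that a lower-order term gives strict drift on this set, and they apply a drift theorem.
For us, the degenerate set consists of the dark states, and the decisive term is the It\^o correction.
It is positive for the energy, but negative for our modified function.

\textbf{Dynamics on symmetric networks.}
We give a network that has exactly dark states and more than one steady state.
Hence, Theorem~\ref{thm:rate} does not extend to all graphs.

\paragraph{Outline}
Section~\ref{sec:related} reviews earlier work, and Section~\ref{sec:prelim} defines the model.
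Section~\ref{sec:results} states the results and explains the potential.
Section~\ref{sec:symmetric} treats the symmetric example, and Section~\ref{sec:outlook} lists open questions.
The appendix contains the proofs of the results in Section~\ref{sec:results}.

\section{Related Work}\label{sec:related}

We compare first our statements and then our methods with the literature.

\textbf{Novelty of the result.}
For anharmonic chains whose springs dominate, existence goes back to Eckmann, Pillet, and Rey-Bellet~\cite{EPR99} and to Eckmann and Hairer~\cite{EH00}.
Rey-Bellet and Thomas~\cite{RT02} and Carmona~\cite{Car07} gave probabilistic proofs.
Cuneo, Eckmann, Hairer, and Rey-Bellet~\cite{CEHR18} extended the theory to networks.
Their existence theorem assumes controllability (their Condition~C1) and that the springs dominate (their Condition~C5).
Theorem~\ref{thm:main} assumes neither, but it is restricted to harmonic springs.

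The closest work is by Hairer and Mattingly~\cite{HM09}.
They prove existence and uniqueness for three oscillators with harmonic springs, baths at both ends, and pinning $|q|^{2s}/(2s)$ with real $s>3/2$.
They also predict the rate of energy loss in longer chains.
Related results cover chains of three and four rotors~\cite{CEP15,CE16}.
In all of these systems, each bath has a single neighbor, so the interference described above does not arise.
Recent functional inequalities for steady states~\cite{Lu26} concern weakly anharmonic chains.

\textbf{Novelty of our analysis.}
With~\cite{KK26}, we share the broad strategy, but no lemma.
Correctors that average out a fast oscillator are used in~\cite{HM09}, and sums of exponentials with cutoffs are used in~\cite{CE16}.
Our covering by resonances and our use of convexity come from Nekhoroshev theory~\cite{Nek77,Loc92}; see~\cite{DH15} for an application of such ideas to heat conduction.
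The loop integral that we use as an adiabatic invariant is due to Kruskal~\cite{Kru62}.
Lemma~\ref{lem:interp} is a Landau--Kolmogorov inequality, proved with cross terms as in hypocoercivity~\cite{Vil09}.
It is also classical that a random Hamiltonian force gives an action variable a drift equal to the derivative of its diffusivity~\cite{LL92}.
To our knowledge, the new step is to use the sign of this drift to control dark states, together with an estimate of the friction that is precise enough not to hide it.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.}
We write $[n]=\{1,\dots,n\}$, and $|\cdot|$ is the Euclidean norm.
The letters $c$ and $C$ denote positive constants that may change between occurrences.
They may depend on all parameters of the network and on the number $\beta$ below.
Mutually singular probability measures have total-variation distance~$2$.

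\paragraph{Strongly pinned networks.}
Fix a connected simple graph on $[n]$.
Let $k_{ij}=k_{ji}>0$ for each edge $\{i,j\}$, and let $k_{ij}=0$ otherwise.
Fix an integer $s\ge2$ and polynomials $V_1,\dots,V_n$ of degree $2s$ with positive leading coefficients.
The energy of a state $z=(q,p)\in\R^{2n}$ is
\[
 H(z)=\sum_{j}\Bigl(\frac{p_j^2}{2}+V_j(q_j)\Bigr)+\sum_{i<j}\frac{k_{ij}}{2}(q_i-q_j)^2 .
\]
After adding a constant, we have $H\ge1$.
Let $B\subseteq[n]$ be a non-empty set of \emph{baths}.
Each $b\in B$ has a friction coefficient $\gamma_b>0$ and a temperature $T_b>0$.
Let $\gamma_j=T_j=0$ for $j\notin B$, and let $T_{\max}=\max_bT_b$.
Sums over $b$ always range over $B$.
A \emph{strongly pinned network} is the diffusion
\[
 \dd q_j=p_j\,\dd t,\qquad
 \dd p_j=-\partial_{q_j}H\,\dd t-\gamma_jp_j\,\dd t+\sqrt{2\gamma_jT_j}\,\dd W_j ,
\]
with independent Brownian motions $W_j$.
We denote its generator by $L$ and its transition kernels by $\cP_t$.
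Since $H$ has compact sublevel sets and
\begin{equation}\label{eq:LH}
 LH=\sum_b\gamma_b(T_b-p_b^2)\le C,
\end{equation}
the process does not explode and is Feller.
A \emph{steady state} is a probability measure that is invariant under all $\cP_t$.

\paragraph{Radius and controllability.}
Our bounds are stated in terms of
\[
 \rho=\max\Bigl\{1,\ \max_{j\in[n]}\operatorname{dist}(j,B)\Bigr\}
 \qquad\text{and}\qquad
 \kappa=\frac{2\rho(s-1)}{s}.
\]
For quartic pinning, $\kappa=\rho$.
Consider the procedure that first marks $B$ and then, whenever a marked vertex has exactly one unmarked neighbor, marks this neighbor.
Following~\cite{CEHR18}, we say that $B$ \emph{controls} the graph if all vertices end up marked.
In this case, H\"ormander's condition holds, and the kernels $\cP_t$ with $t>0$ have densities that are smooth in both arguments~\cite[Sections~3 and~4]{CEHR18}.

\paragraph{Drift analysis.}
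We obtain rates from the following drift theorem, which goes back to Douc, Fort, and Guillin~\cite{DFG09}.
We use the formulation of Hairer~\cite[Theorem~4.1]{Hai21}, specialized to our diffusion.

\begin{theorem}[Subgeometric drift]\label{thm:drift}
Let $F\colon\R^{2n}\to[1,\infty)$ be smooth with compact sublevel sets.
Let $\varphi$ be strictly concave and increasing to infinity, with $\varphi(0)=0$.
Suppose that
\begin{enumerate}
\item $LF\le C-\varphi(F)$, and
\item for each compact set $\mathcal K$, there is a $t>0$ with $\sup_{z,z'\in\mathcal K}\|\cP_t(z,\cdot)-\cP_t(z',\cdot)\|_{\TV}<2$.
\end{enumerate}
Then there is a unique steady state.
Moreover, with $\Phi(y)=\int_1^y\dd u/\varphi(u)$, all $z,z'$ and $t\ge0$ satisfy
$\|\cP_t(z,\cdot)-\cP_t(z',\cdot)\|_{\TV}\le C\,(F(z)+F(z'))/\Phi^{-1}(t)$.
\end{theorem}

\section{Steady States of Strongly Pinned Networks}\label{sec:results}

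Our main result needs no assumptions beyond the definition of the model.

\begin{theorem}\label{thm:main}
Every strongly pinned network has the following properties.
\begin{enumerate}
\item A steady state exists.
In fact, for each state $z$, the measures $t^{-1}\int_0^t\cP_u(z,\cdot)\,\dd u$ with $t\ge1$ are tight, and each of their limit points as $t\to\infty$ is a steady state.
\item For each $\beta\in(0,1/T_{\max})$, there is a $C$ such that all steady states $\pi$ satisfy $\int e^{\beta H}\dd\pi\le C$.
\item There are constants $h$ and $C$ such that, from each state $z$, the expected time to reach $\{H\le h\}$ is at most $CH(z)^{1+\kappa}$.
\end{enumerate}
\end{theorem}

With controllability, we also obtain convergence.

\begin{theorem}\label{thm:rate}
If the baths of a strongly pinned network control the graph, then the steady state $\pi$ is unique.
For each $\beta\in(0,1/T_{\max})$, there are $c,C>0$ such that, for all $z$ and $t\ge0$,
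\[
 \|\cP_t(z,\cdot)-\pi\|_{\TV}\le C\exp\bigl(\beta H(z)-c\,t^{1/(1+\kappa)}\bigr).
\]
\end{theorem}

\paragraph{Proof overview.}
Both results follow from the existence of the following potential.

\begin{theorem}\label{thm:potential}
For every strongly pinned network and each $\beta\in(0,1/T_{\max})$, there is a smooth $F\colon\R^{2n}\to[1,\infty)$ such that $\ln F=(\beta+o(1))H$ as $H\to\infty$ and
\[
 LF\le C-c\,H^{-\kappa}F .
\]
\end{theorem}

We cover the states of large energy by small patches and construct one potential on each patch.
We then add up their exponentials.
The next two subsections describe these steps informally.

\subsection{Deriving a Suitable Potential}

Without noise, $H$ is a Lyapunov function.
By~\eqref{eq:LH}, its derivative vanishes when the particles at the baths are at rest, and the noise then pushes it in the wrong direction.
We repair this in three steps.

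First, we write the uncoupled energy as a convex function of the actions $I_j$ of the oscillators.
We replace it by its tangent plane at a target $I^*$, whose slope is the frequency vector $\omega$ at $I^*$.
A small correction turns $\omega\cdot I$ into a function $E$ that the Hamiltonian forces change only negligibly.
To leading order, friction changes $E$ at the rate $-\sum_b\gamma_b\av{v_b^2}$.
Here, $v_b$ is the rapidly oscillating part of the velocity at $b$, and $\av{\cdot}$ is the average over the fast motion.

Second, we remove the errors in this statement.
This matters because $v_b$ may vanish, so that an error which is small compared to the typical size of $v_b^2$ can still dominate.
We therefore derive an identity for the friction that holds to all orders (Lemma~\ref{lem:identities}).
Its unwanted part is at most a small multiple of $\av{v_b^2}$ plus a time derivative (Lemma~\ref{lem:friction}).
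We cancel this derivative by adjusting $E$.

Third, we compute the It\^o correction.
An oscillator with action $I$ has amplitude of order $I^{1/(s+1)}$ and frequency $\Omega$ of order $I^{(s-1)/(s+1)}$.
Each edge attenuates its signal by a factor $\Omega^{-2}$.
A bath at distance $d\ge1$ thus makes $I$ diffuse with a diffusivity proportional to $I^{2/(s+1)}\Omega^{-4d}$.
This is a \emph{decreasing} function of $I$, and its derivative is the drift caused by the noise.
For the friction, the signals of different oscillators are added and then squared.
For the It\^o correction, each oscillator contributes its own negative term, so nothing cancels (Lemma~\ref{lem:noise}).

\subsection{Applying the Drift Theorem}

We raise each tangent plane slightly.
By strict convexity, it then lies above the energy near its target and below the energy near the boundary of its patch.
Every state of large energy is near some target.
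In the sum of the exponentials, a term is therefore only cut off where another term is much larger.
This proves Theorem~\ref{thm:potential}.
Theorem~\ref{thm:main} follows from Dynkin's formula, and Theorem~\ref{thm:rate} follows from Theorem~\ref{thm:drift}.

\section{Dynamics on Symmetric Networks}\label{sec:symmetric}

The following example shows that the noise is needed for the return to bounded energy, and that uniqueness needs an extra assumption.

\begin{proposition}
Let $m\ge1$.
Consider the path on $\{-m,\dots,m\}$ with unit springs, pinning $q^4/4$, and $B=\{0\}$.
If the noise is removed and the friction is kept, then there are solutions of constant and arbitrarily large energy.
With noise, there are at least two steady states.
\end{proposition}

\begin{proof}
Without noise, the subspace on which $(q_{-j},p_{-j})=-(q_j,p_j)$ for all $j$ is invariant.
On it, $p_0=0$, so the energy is conserved.
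With noise, the subspace on which $(q_{-j},p_{-j})=(q_j,p_j)$ for all $j$ is invariant, by pathwise uniqueness.
It is closed, so it carries a steady state by Theorem~\ref{thm:main}.
The Gibbs measure at temperature $T_0$ is a steady state that gives this subspace no mass.
\end{proof}

Interference also occurs under controllability.
If we add baths with equal friction at $\pm m$, then the baths control the path, but the noise-free antisymmetric motions remain invisible at the vertex~$0$.

\section{Outlook}\label{sec:outlook}

We do not claim that the exponent $1/(1+\kappa)$ is optimal.
For chains, the calculation in~\cite{HM09} suggests that an energy $H$ is lost in time $H^{\kappa}$ instead of $H^{1+\kappa}$.
Our bound allows the process to stay dark at all times.
Improving it on all graphs requires an estimate of how quickly dark states are left.

Our proof uses harmonic springs, because the leading signal at a bath then does not depend on the slow oscillators in between.
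It does not cover anharmonic springs, networks of rotors, or pinning potentials of different degrees.

\begin{thebibliography}{CEHR18}
\small
\bibitem[BLR00]{BLR00} F.~Bonetto, J.~L.~Lebowitz, and L.~Rey-Bellet. Fourier's law: a challenge to theorists. In \emph{Mathematical Physics 2000}, Imperial College Press, 2000.
\bibitem[Car07]{Car07} P.~Carmona. Existence and uniqueness of an invariant measure for a chain of oscillators in contact with two heat baths. \emph{Stochastic Process. Appl.} 117 (2007).
\bibitem[CE16]{CE16} N.~Cuneo and J.-P.~Eckmann. Non-equilibrium steady states for chains of four rotors. \emph{Comm. Math. Phys.} 345 (2016).
\bibitem[CEHR18]{CEHR18} N.~Cuneo, J.-P.~Eckmann, M.~Hairer, and L.~Rey-Bellet. Non-equilibrium steady states for networks of oscillators. \emph{Electron. J. Probab.} 23 (2018). arXiv:1712.09413.
\bibitem[CEP15]{CEP15} N.~Cuneo, J.-P.~Eckmann, and C.~Poquet. Non-equilibrium steady state and subgeometric ergodicity for a chain of three coupled rotors. \emph{Nonlinearity} 28 (2015).
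\bibitem[DFG09]{DFG09} R.~Douc, G.~Fort, and A.~Guillin. Subgeometric rates of convergence of $f$-ergodic strong Markov processes. \emph{Stochastic Process. Appl.} 119 (2009).
\bibitem[DH15]{DH15} W.~De~Roeck and F.~Huveneers. Asymptotic localization of energy in nondisordered oscillator chains. \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem[EH00]{EH00} J.-P.~Eckmann and M.~Hairer. Non-equilibrium statistical mechanics of strongly anharmonic chains of oscillators. \emph{Comm. Math. Phys.} 212 (2000).
\bibitem[EPR99]{EPR99} J.-P.~Eckmann, C.-A.~Pillet, and L.~Rey-Bellet. Non-equilibrium statistical mechanics of anharmonic chains coupled to two heat baths at different temperatures. \emph{Comm. Math. Phys.} 201 (1999).
\bibitem[GLM26]{GLM26} P.~Germain, J.~La, and A.~Menegaki. A review on the kinetic theory of oscillator chains. arXiv:2606.01358, 2026.
\bibitem[Hai21]{Hai21} M.~Hairer. \emph{Convergence of Markov Processes}. Lecture notes, 2021.
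\bibitem[HM09]{HM09} M.~Hairer and J.~C.~Mattingly. Slow energy dissipation in anharmonic oscillator chains. \emph{Comm. Pure Appl. Math.} 62 (2009). arXiv:0712.3884.
\bibitem[KK26]{KK26} N.~Klodt and M.~S.~Krejca. A tight epidemic threshold for competing stochastic infection processes with mutually exclusive immunity. arXiv preprint, May 2026.
\bibitem[Kru62]{Kru62} M.~Kruskal. Asymptotic theory of Hamiltonian and other systems with all solutions nearly periodic. \emph{J. Math. Phys.} 3 (1962).
\bibitem[LL92]{LL92} A.~J.~Lichtenberg and M.~A.~Lieberman. \emph{Regular and Chaotic Dynamics}. 2nd ed., Springer, 1992.
\bibitem[Loc92]{Loc92} P.~Lochak. Canonical perturbation theory via simultaneous approximation. \emph{Russian Math. Surveys} 47 (1992).
\bibitem[Lu26]{Lu26} J.~Lu. Log-Sobolev inequalities for boundary-driven anharmonic chains. arXiv:2607.13953, 2026.
\bibitem[Nek77]{Nek77} N.~N.~Nekhoroshev. An exponential estimate of the time of stability of nearly-integrable Hamiltonian systems. \emph{Russian Math. Surveys} 32 (1977).
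\bibitem[RT02]{RT02} L.~Rey-Bellet and L.~E.~Thomas. Exponential convergence to non-equilibrium stationary states in classical statistical mechanics. \emph{Comm. Math. Phys.} 225 (2002).
\bibitem[Vil09]{Vil09} C.~Villani. Hypocoercivity. \emph{Mem. Amer. Math. Soc.} 202 (2009).
\end{thebibliography}

\appendix

\section{Mathematical Tools}

Fix $\beta\in(0,1/T_{\max})$.
The \emph{scale} $a$ ranges over the powers of two above a sufficiently large constant.
No constant depends on $a$ or on the patches defined below.

\subsection{Rescaling}

Let $\lambda=a^{2s}$ and $\nu=a^{s-1}$.
Since $s\ge2$, we have $\nu\ge a$ and $\nu^4\ge\lambda$.
We write the original variables as $(aq,a^sp)$ and keep the letter $H$ for the unscaled energy.
In the variables $(q,p)$,
\[
 L=\nu X+\lambda^{-1}\sum_b\gamma_bT_b\,\partial_{p_b}^2,
\]
where the vector field $X$ is given by
\begin{equation}\label{eq:X}
 Xq_j=p_j,\qquad Xp_j=-f_j(q_j)+\nu^{-2}\sum_ik_{ij}q_i-\nu^{-1}\gamma_jp_j .
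\end{equation}
Here, $f_j(y)=a^{1-2s}V_j'(ay)+\nu^{-2}y\sum_ik_{ij}$.
This equals $\mu_jy^{2s-1}$, for a constant $\mu_j>0$, plus a polynomial with coefficients $O(1/a)$.
Let
\[
 h_j=\frac{p_j^2}{2}+\frac{\mu_jq_j^{2s}}{2s},\qquad H_0=\sum_jh_j,
\]
and let $X_0$ be the Hamiltonian vector field of $H_0$.
On bounded sets, $H/\lambda=H_0+O(1/a)$.

Away from the origin, $h_j$ has smooth action--angle coordinates $(\theta_j,I_j)\in(\R/2\pi\mathbb Z)\times(0,\infty)$ with $\dd q_j\wedge\dd p_j=\dd\theta_j\wedge\dd I_j$.
We set $I_j=0$ at the origin.
By homogeneity,
\[
 h_j=c_jI_j^{\frac{2s}{s+1}},\qquad
 \Omega_j(I_j):=\frac{\dd h_j}{\dd I_j}=c_j'I_j^{\frac{s-1}{s+1}},\qquad
 q_j=I_j^{\frac1{s+1}}\phi_j(\theta_j),\qquad
 p_j=\Omega_j(I_j)\,\partial_{\theta_j}q_j .
\]
The function $\phi_j$ is smooth and non-constant, and it has mean zero because $h_j$ is even.
The mean of $p_j\partial_{\theta_j}q_j$ over $\theta_j$ is $I_j$.
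We use the Poisson bracket $\{f,g\}=\sum_j(\partial_{q_j}f\,\partial_{p_j}g-\partial_{p_j}f\,\partial_{q_j}g)$.

\subsection{Patches}

Let
\[
 M=4n+4,\qquad M'=(2s+1)M+1,\qquad N=a^\eta,\qquad \sigma_i=N^{-(2M')^{n-i}}\quad(0\le i\le n),
\]
where the constant $\eta>0$ is so small that $\sigma_0^{M'}\ge a^{-1/100}$.

\begin{definition}
A \emph{patch} of scale $a$ consists of a number $\sigma\in\{\sigma_0,\dots,\sigma_n\}$ and a \emph{target} $I^*\in\R_{\ge0}^n$ with $1/2\le H_0(I^*)\le2\cdot4^s$, such that $\omega=(\Omega_j(I_j^*))_j$ satisfies
\begin{equation}\label{eq:gap}
 m\cdot\omega=0\quad\text{or}\quad|m\cdot\omega|\ge\sigma
 \qquad\text{for all }m\in\mathbb Z^n\text{ with }|m|\le N .
\end{equation}
A vertex $j$ is \emph{fast} if $\omega_j>0$, and \emph{slow} otherwise.
We set
\[
 r=\sigma^M,\qquad \Delta=r^{2s+1},\qquad K(I)=H_0(I)-H_0(I^*)-\omega\cdot(I-I^*).
\]
\end{definition}

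Each patch has a fast vertex, and each fast vertex has $\sigma\le\omega_j\le C$.
By convexity, $K\ge0$.
Our choice of $\eta$ gives
\begin{equation}\label{eq:sizes}
 \sigma\le1/N=a^{-\eta},\qquad \Delta\ge a^{-1/100},\qquad r^{-50}\le a^{1/10}.
\end{equation}

\begin{lemma}\label{lem:cover}
For each scale, there is a family of at most $Ca^n$ patches such that each state with $1\le H_0\le4^s$ satisfies $K\le\Delta/2$ for one of them.
\end{lemma}

\begin{proof}
The frequency vectors $\Omega(I)$ of these states form a bounded set.
Choose a $(1/a)$-net of at most $Ca^n$ points in this set, and let $\omega^0$ be one of them.
Start with $\Lambda_0=\{0\}$.
Given a subspace $\Lambda_i$, let $\omega^i$ be the orthogonal projection of $\omega^0$ onto $\Lambda_i^\perp$.
If $(\omega^i,\sigma_i)$ satisfies~\eqref{eq:gap}, then stop.
Otherwise, choose an integer vector $m$ with $|m|\le N$ and $0<|m\cdot\omega^i|<\sigma_i$, and let $\Lambda_{i+1}=\Lambda_i+\R m$.
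The dimension increases, so we stop at some $i\le n$.

The distance from $m$ to $\Lambda_i$ is a ratio of volumes of parallelepipeds spanned by the chosen integer vectors.
The numerator is at least $1$, and the denominator is at most $N^i$.
Hence, $|\omega^{i+1}-\omega^i|\le N^i\sigma_i$.
If we stop at $i\ge1$, then
\[
 |\omega^i-\omega^0|\le nN^{n-1}\sigma_{i-1}=nN^{n-1}\sigma_i^{2M'}\le\sigma_i^{M'} ,
\]
and the final bound is trivial for $i=0$.
Let $(\omega,\sigma)=(\omega^i,\sigma_i)$.
Each $\omega_j$ is zero or has modulus at least $\sigma$, and it is within $\sigma^{M'}$ of a non-negative number.
So $\omega_j\ge0$, and $I^*=\Omega^{-1}(\omega)$ defines a patch, by continuity of $\Omega^{-1}$.
If $|\Omega(I)-\omega^0|\le1/a$, then convexity gives
\[
 K(I)\le(\Omega(I)-\omega)\cdot(I-I^*)\le C(\sigma^{M'}+1/a)\le\Delta/2. \qedhere
\]
\end{proof}

\subsection{Sizes and averages}

On a patch, we use as coordinates the angles $\theta_j$ of the fast vertices and the vector $x$ with entries
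\[
 (I_j-I_j^*)/r\quad(j\text{ fast}),\qquad q_j/r,\quad p_j/r^2\quad(j\text{ slow}).
\]
Let $\cD_\tau=\{\|x\|_\infty<\tau\}$.
For fast $j$, we have $I_j^*\ge c\sigma^3\gg r$, so these coordinates are smooth on $\cD_2$.
A fast vertex contributes at least $c(I_j-I_j^*)^2$ to $K$ on bounded sets, and a slow vertex contributes $h_j$.
As $s\ge2$, this shows that
\begin{equation}\label{eq:Klower}
 K\ge c\,r^{2s}\min\{1,\|x\|_\infty\}^{2s}\qquad\text{whenever }H_0\le4^{s+1}.
\end{equation}

For a positive number $w$ that depends on the patch, we write $f\in S(w)$ if $f$ and each of its derivatives in $(\theta,x)$ are $O(w)$.
The implicit constants may depend on the order of the derivative.
For vector fields and differential forms, this notation refers to the coefficients in these coordinates.

Let $R$ be a large constant, which is fixed last and on which implicit constants may depend.
A term is \emph{negligible} if it lies in $S(a^{C-R})$ with $C$ independent of $R$.
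We write $\equiv$ for equality up to a negligible term.
The sizes $w$ to which we apply the lemmas below satisfy $w\ge a^{-C}$ with $C$ independent of $R$.
Thus, negligible terms can be absorbed in $S(w)$.

Let $Y=\sum_{j\text{ fast}}\omega_j\partial_{\theta_j}$ and $\varepsilon=a^{-9/10}$.
We have $q_j,p_j\in S(1)$ for all $j$.
For fast $j$, we have $\Omega_j(I_j)-\omega_j\in S(\omega_jr/I_j^*)\subseteq S(r/\sigma^2)$.
For slow $j$, the Hamiltonian vector field of $h_j$ lies in $S(r)$.
Also, $\partial_{p_j}=\{q_j,\cdot\}\in S(r^{-2})$ for all $j$.
Therefore,
\begin{equation}\label{eq:split}
 X_0-Y\in S(\sigma^3)\qquad\text{and}\qquad X-X_0\in S(\varepsilon).
\end{equation}

The closure of the flow of $Y$ is a compact group of translations of the angles.
Let $\av f$ be the average of $f$ over this group, and let
\[
 \widetilde f=f-\av f,\qquad \|f\|^2=\av{|f|^2}.
\]
Note that $\|f\|^2$ is a function.
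The average keeps exactly the Fourier modes $e^{\mathrm im\cdot\theta}$ with $m\cdot\omega=0$.
We call $f$ \emph{invariant} if $\widetilde f=0$, and \emph{centered} if $\av f=0$.
These notions apply to tensors coefficient by coefficient.
Averaging preserves $S(w)$.
It commutes with the exterior derivative, and with contraction and Lie derivative along invariant vector fields, such as $X_0$.

For $f=\sum_mf_m(x)e^{\mathrm im\cdot\theta}$, let
\[
 Jf=\sum_{|m|\le N,\ m\cdot\omega\ne0}\frac{f_m(x)}{\mathrm i\,m\cdot\omega}\,e^{\mathrm im\cdot\theta}.
\]
The Fourier coefficients of $f\in S(w)$ decay faster than each power of $|m|$.
Together with~\eqref{eq:gap}, this gives
\begin{equation}\label{eq:J}
 Jf\in S(w/\sigma),\qquad YJf-\widetilde f=JYf-\widetilde f\in S(wa^{-l})\quad\text{for every fixed }l .
\end{equation}

\begin{lemma}\label{lem:solve}
Let $\cA$ be a linear operator that commutes with averaging and maps $S(w')$ into $S(\sigma^2w')$ for each $w'$.
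Let $a^{-C}\le w\le1$.
\begin{enumerate}
\item If $f\in S(1)$ is centered and $(Y+\cA)f\in S(w)$, then $f\in S(w/\sigma)$.
\item If $g\in S(w)$ is centered, then there is an $f\in S(w/\sigma)$ with $(Y+\cA)f\equiv g$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim, apply $J$.
By~\eqref{eq:J}, $f\in S(w')$ implies $f\in S(\sigma w'+w/\sigma)$.
Since $\sigma\le a^{-\eta}$, a bounded number of repetitions proves the claim.
For the second claim, take $f=\sum_{l<l_0}(-J\cA)^lJg$ with a large constant $l_0$.
\end{proof}

The next lemma bounds derivatives of a function by the function itself.
This remains useful where the function is much smaller than its typical size.

\begin{lemma}\label{lem:interp}
Let $f\in S(w)$ be centered, with $w\le1$, and let $Z\in S(\sigma^3)$ be an invariant vector field.
There is an invariant $u\in S(w^2)$ such that, up to negligible terms,
\[
 \sigma^2\|f\|^2\le\|Yf\|^2\le C\sigma^{-2}\|f\|^2
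 \qquad\text{and}\qquad
 \|Zf\|^2\le C\sigma^4\|f\|^2+(Y+Z)u .
\]
\end{lemma}

\begin{proof}
The modes of $f$ with $|m|>N$ are negligible, and the others satisfy $\sigma\le|m\cdot\omega|\le CN\le C/\sigma$.
The first claim is thus Parseval's identity on each orbit of the group.

For $l\ge0$, let $y_l=\sigma^{-4l}\|Z^lf\|^2\in S(\sigma^{2l}w^2)$.
For $l\ge1$, the product rule and the inequality of arithmetic and geometric means give
\[
 Z\bigl(\sigma^{-4l}\av{Z^{l-1}f\cdot Z^lf}\bigr)
 =y_l+\sigma^{-4l}\av{Z^{l-1}f\cdot Z^{l+1}f}
 \ge y_l-\tfrac12(y_{l-1}+y_{l+1}).
\]
Choose a constant $l_0$ for which $y_{l_0+1}$ is negligible, and let
\[
 u=\sigma^4\sum_{l=1}^{l_0}l(l_0+1-l)\,\sigma^{-4l}\av{Z^{l-1}f\cdot Z^lf}\in S(w^2).
\]
The weights $l(l_0+1-l)$ have second difference $-2$.
Summation by parts yields
\[
 \sigma^{-4}Zu\ge\sum_{l=1}^{l_0}y_l-\frac{l_0}{2}(y_0+y_{l_0+1})\ge y_1-\frac{l_0}{2}(y_0+y_{l_0+1}).
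\]
As $Yu=0$, this is the second claim.
\end{proof}

\section{Deriving the Potential}

Throughout this section, we work on one patch.

\subsection{Separating the fast motion}

We bring the noise-free dynamics, \emph{including the friction}, into normal form.
The change of variables is therefore not symplectic.

\begin{lemma}\label{lem:normal}
There is a smooth embedding $\Psi\colon\cD_{3/2}\to\cD_2$ with $\Psi-\mathrm{id}\in S(\varepsilon/\sigma)$ and $\Psi(\cD_{1/2})\supseteq\cD_{1/4}$, and an invariant vector field $Z\in S(\sigma^3)$, such that $A=Y+Z$ satisfies
\[
 \Psi^*X\equiv A\qquad\text{and}\qquad A-X_0\in S(\varepsilon).
\]
\end{lemma}

\begin{proof}
Suppose that the field has been brought into the form $X'=Y+Z+U$, where $Z$ is invariant, $Y+Z-X_0\in S(\varepsilon)$, and $U\in S(w)$ with $w\le\varepsilon$.
By~\eqref{eq:split}, this holds initially with $w=\varepsilon$, and it implies $Z\in S(\sigma^3)$.
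Let $\Psi_t$ be the flow of $JU\in S(w/\sigma)$.
On a slightly smaller domain, Taylor's formula gives
\[
 \Psi_1^*X'=X'+[JU,X']+\int_0^1(1-t)\,\Psi_t^*\bigl[JU,[JU,X']\bigr]\,\dd t .
\]
By~\eqref{eq:J}, we have $[JU,Y]+\widetilde U\in S(\sigma w)$.
Moreover, $[JU,Z+U]\in S(\sigma^2w)$, and the integral lies in $S(w^2/\sigma)\subseteq S(\sigma w)$.
So $\Psi_1^*X'$ has the same form, with $Z+\av U$ in place of $Z$ and $\sigma w$ in place of $w$.
After a bounded number of steps, the remainder lies in $S(a^{-R})$.
Let $\Psi$ be the composition of the maps.
Each of them, and each of their inverses, moves points by $O(\varepsilon/\sigma)=o(1)$, which gives the claims about the domains.
\end{proof}

From now on, all objects are defined on $\cD_{3/2}$.
Let
\[
 Q_j=q_j\circ\Psi,\qquad P_j=p_j\circ\Psi,\qquad \xi_j=\widetilde{Q_j},\qquad D_b=\Psi^*\partial_{p_b}.
\]
Then $Q_j-q_j$ and $P_j-p_j$ lie in $S(\varepsilon/\sigma)$, and~\eqref{eq:X} becomes
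\begin{equation}\label{eq:Newton}
 AQ_j\equiv P_j,\qquad A^2Q_j+\nu^{-1}\gamma_jAQ_j+f_j(Q_j)\equiv\nu^{-2}\sum_ik_{ij}Q_i .
\end{equation}

We next compute the signal $\xi_j$ to leading order.
Let $d_j$ be the distance from $j$ to the set of fast vertices, and let $w_j=(\nu\sigma)^{-2d_j}$.
For a fast vertex $l$, let $c_{jl}\ge0$ be the $(j,l)$ entry of the $d_j$-th power of the matrix $(k_{ij})$.
For each $j$, at least one $c_{jl}$ is positive.
Let $\phi_{l,d}$ be the periodic function of mean zero whose $2d$-th derivative is $\phi_l$.
Define
\[
 \zeta_j=\sum_{l\text{ fast}}\zeta_{jl},\qquad
 \zeta_{jl}=c_{jl}\,\bigl(\nu\,\Omega_l(I_l)\bigr)^{-2d_j}I_l^{\frac1{s+1}}\phi_{l,d_j}(\theta_l).
\]
The function $\zeta_j$ is centered and lies in $S(w_j)$.
For fast $j$, it equals $q_j$.
For slow $j$, we have
\begin{equation}\label{eq:zeta}
 X_0^2\zeta_j=\nu^{-2}\sum_{i\colon d_i=d_j-1}k_{ij}\zeta_i .
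\end{equation}

\begin{lemma}\label{lem:signal}
For each vertex $j$, we have $\xi_j\in S(w_j)$ and $\xi_j-\zeta_j\in S(w_jr^2/\sigma^2)$.
\end{lemma}

\begin{proof}
For fast $j$, this follows from $Q_j-q_j\in S(\varepsilon/\sigma)$.
Let $j$ be slow, so that $Q_j\in S(r)$.
Then
\[
 f_j(Q_j)=f_j(\av{Q_j})+g_j\xi_j,\qquad\text{where}\quad g_j=\int_0^1f_j'(\av{Q_j}+t\xi_j)\,\dd t\in S(r^2).
\]
The centered part of~\eqref{eq:Newton} is
\begin{equation}\label{eq:xi}
 A^2\xi_j\equiv\nu^{-2}\sum_ik_{ij}\xi_i-\widetilde{g_j\xi_j}-\nu^{-1}\gamma_jA\xi_j .
\end{equation}
Suppose that $\xi_i\in S(w')$ for all neighbors $i$ of $j$, and that $\xi_j\in S(w'')$.
Two applications of Lemma~\ref{lem:solve} give $\xi_j\in S((\nu\sigma)^{-2}w'+r^2\sigma^{-2}w'')$.
Starting from $w''=1$ and repeating this a bounded number of times, we get $\xi_j\in S((\nu\sigma)^{-2}w')$.
By induction on $d$, it follows that $\xi_j\in S((\nu\sigma)^{-2d})$ whenever $d_j\ge d$.
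This is the first claim.

For the second claim, we use induction on $d_j$.
Subtract~\eqref{eq:zeta} from~\eqref{eq:xi}.
The neighbors with $d_i=d_j-1$ contribute a term in $S(r^2w_j)$, by the induction hypothesis.
The other neighbors and the last two terms of~\eqref{eq:xi} also lie in $S(r^2w_j)$, by the first claim.
The same is true for $(A^2-X_0^2)\zeta_j\in S(\varepsilon w_j)$.
Hence, $A^2(\xi_j-\zeta_j)\in S(r^2w_j)$, and we apply Lemma~\ref{lem:solve} twice.
\end{proof}

\subsection{Replacing the energy}

For the rest of this section, let
\[
 \ell=\min_{b\in B}d_b,\qquad w=(\nu\sigma)^{-2\ell},\qquad v_b=YQ_b=Y\xi_b .
\]
Note that $\ell\le\min\{\rho,n-1\}$.
By Lemma~\ref{lem:signal} and~\eqref{eq:Newton}, the functions $\xi_b$, $v_b$, and $\widetilde{P_b}$ lie in $S(w)$.
We write $\iota$ for contraction and $\Lie$ for the Lie derivative, and we define
\[
 \Theta=\sum_jP_j\,\dd Q_j,\qquad
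 \Sigma=-\dd\Theta=\sum_j\dd Q_j\wedge\dd P_j,\qquad
 E=\iota_Y\av\Theta,\qquad
 \alpha=\iota_Y\widetilde\Sigma .
\]
The function $E$ is Kruskal's loop integral for the damped flow.
The centered one-form $\alpha$ measures the failure of the flow of $Y$ to preserve $\Sigma$.

\begin{lemma}\label{lem:identities}
We have $E-\omega\cdot I\in S(\varepsilon/\sigma)$ and $\widetilde\Sigma,\alpha\in S(\varepsilon w)$.
Moreover,
\begin{align}
 \nu AE&\equiv-\sum_b\gamma_b\av{v_b^2+v_b\,Z\xi_b},\label{eq:AE}\\
 \nu\Lie_A\alpha&\equiv-\sum_b\gamma_b\bigl(v_b\,\dd P_b-(Av_b)\,\dd Q_b\bigr)^{\sim},\label{eq:alpha}\\
 D_bE&=v_b-\alpha(D_b).\label{eq:DE}
\end{align}
\end{lemma}

\begin{proof}
We have $E=\sum_j\av{P_j\,YQ_j}$ and $\av{p_j\,Yq_j}=\omega_jI_j$, which gives the first claim.

All forces in~\eqref{eq:X} except for the friction are gradients.
Thus, $\Lie_X\sum_jp_j\,\dd q_j$ equals an exact form minus $\nu^{-1}\sum_b\gamma_bp_b\,\dd q_b$.
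Pulling back, we obtain a function $g$ with
\begin{equation}\label{eq:Theta}
 \Lie_A\Theta\equiv\dd g-\nu^{-1}\sum_b\gamma_bP_b\,\dd Q_b,
 \qquad
 \Lie_A\Sigma\equiv-\nu^{-1}\sum_b\gamma_b\,\dd Q_b\wedge\dd P_b .
\end{equation}
Contract the first identity with $Y$ and average.
Since $[Y,A]=0$ and $\av{Yg}=0$, this gives $\nu AE\equiv-\sum_b\gamma_b\av{P_bv_b}$.
As $v_b$ is centered and $\widetilde{P_b}\equiv v_b+Z\xi_b$, we get~\eqref{eq:AE}.

The centered part of $\dd Q_b\wedge\dd P_b$ lies in $S(w)$.
The second identity in~\eqref{eq:Theta} and Lemma~\ref{lem:solve} with $\cA=\Lie_Z$ give $\widetilde\Sigma\in S(w/(\nu\sigma))\subseteq S(\varepsilon w)$.
Contracting the centered part of the same identity with $Y$, and using $YP_b\equiv Av_b$, gives~\eqref{eq:alpha}.

Finally, $\Lie_Y\av\Theta=0$, so Cartan's formula gives $\dd E=\iota_Y\av\Sigma=\iota_Y\Sigma-\alpha$.
By the definition of $D_b$, we have $\Sigma(\cdot,D_b)=\dd Q_b$.
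Evaluating $\dd E$ at $D_b$ proves~\eqref{eq:DE}.
\end{proof}

\subsection{The drift caused by the noise}

The following lemma is the source of strictness on the dark states.

\begin{lemma}\label{lem:noise}
We have $D_b=D_b^0+D_b^1$, where $D_b^0\in S(r^{-3})$ is invariant and $D_b^1\in S(r^{-3}w)$.
Moreover, $D_b^2E\in S(r^{-3}w)$.
If $\ell\ge1$, then
\[
 \sum_b\gamma_bT_b\av{D_b^2E}\le-c\,\nu^{-4\ell}.
\]
\end{lemma}

\begin{proof}
We view two-forms as matrices in the coordinates $(\theta,x)$, so that $D_b=\Sigma^{-1}\nabla Q_b$.
The matrix $\Sigma_0$ of $\sum_j\dd q_j\wedge\dd p_j$ is constant.
Its non-zero entries are $\pm r$ for fast vertices and $\pm r^3$ for slow vertices.
Since $\Sigma-\Sigma_0\in S(\varepsilon/\sigma)$, both $\Sigma^{-1}$ and $\av\Sigma^{-1}$ lie in $S(r^{-3})$.
Furthermore,
\[
 \av\Sigma^{-1}-\Sigma_0^{-1}\in S(r^{-7}\varepsilon),\qquad
 \Sigma^{-1}-\av\Sigma^{-1}=-\Sigma^{-1}\widetilde\Sigma\av\Sigma^{-1}\in S(r^{-6}\varepsilon w).
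\]
Let $D_b^0=\av\Sigma^{-1}\nabla\av{Q_b}$ and $D_b^1=D_b-D_b^0$.
As $\Sigma_0^{-1}\nabla\xi_b=\{\xi_b,\cdot\}$, we obtain
\[
 D_b^1-\{\xi_b,\cdot\}\in S(r^{-7}\varepsilon w).
\]
This gives the stated decomposition.
By~\eqref{eq:DE}, we have $D_bE\in S(w)$, hence $D_b^2E\in S(r^{-3}w)$, and
\[
 D_b^2E=D_b^0\bigl(v_b-\alpha(D_b^0)\bigr)+D_b^1v_b-D_b^1\bigl(\alpha(D_b^0)\bigr)-D_b\bigl(\alpha(D_b^1)\bigr).
\]
The first term is centered, and the last two lie in $S(r^{-6}\varepsilon w^2)$.
Therefore,
\[
 \av{D_b^2E}=\av{\{\xi_b,Y\xi_b\}}+O(r^{-7}\varepsilon w^2).
\]

Write $\xi_b=\zeta_b+e$, where $e\in S(wr^2/\sigma^2)$ by Lemma~\ref{lem:signal}.
The function $\zeta_b$ depends only on fast vertices, so a bracket with $\zeta_b$ or $Y\zeta_b$ costs only a factor $r^{-1}$.
Thus, $\{e,Y\zeta_b\}$ and $\{\zeta_b,Ye\}$ are $O(w^2r/\sigma^2)$.
A general bracket costs a factor $r^{-3}$, so $\{e,Ye\}=O(w^2r/\sigma^4)$.
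As $w^2r/\sigma^4=\nu^{-4\ell}\sigma^{M-4\ell-4}\le\sigma^4\nu^{-4\ell}$, we conclude that
\begin{equation}\label{eq:Ito}
 \av{D_b^2E}=\av{\{\zeta_b,Y\zeta_b\}}+o(\nu^{-4\ell}).
\end{equation}

Functions of different oscillators have zero Poisson bracket.
Also, for a fast vertex $l$, the average $\av\cdot$ of a function of $(\theta_l,I_l)$ is its mean over $\theta_l$.
Integrating by parts in $\theta_l$, we get
\[
 \av{\{\zeta_b,Y\zeta_b\}}
 =\sum_{l\text{ fast}}\omega_l\av{\{\zeta_{bl},\partial_{\theta_l}\zeta_{bl}\}}
 =\sum_{l\text{ fast}}\omega_l\,\partial_{I_l}\av{(\partial_{\theta_l}\zeta_{bl})^2}.
\]
The last average is a positive constant times
\[
 c_{bl}^2\,\nu^{-4d_b}\,I_l^{(2-4d_b(s-1))/(s+1)} .
\]
The exponent of $I_l$ is negative because $d_b\ge1$ and $s\ge2$.
Since $\omega_l\ge cI_l^{(s-1)/(s+1)}$ and $I_l\le C$, the term with index $l$ is at most
\[
 -c\,c_{bl}^2\,\nu^{-4d_b}I_l^{-4d_b(s-1)/(s+1)}\le-c\,c_{bl}^2\,\nu^{-4d_b}.
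\]
All these terms are non-positive, and some pair $(b,l)$ has $d_b=\ell$ and $c_{bl}>0$.
Together with~\eqref{eq:Ito}, this proves the lemma.
\end{proof}

\subsection{Correcting the remaining terms}

Let $\cV=\sum_b\gamma_b\|v_b\|^2$.
We write $f\preceq g$ if there is a \emph{corrector} $u\in S(r^{-10}w^2)$ such that $f\le g+Au$ up to a negligible term.
Such relations can be added and chained.
All correctors below come from Lemmas~\ref{lem:solve} and~\ref{lem:interp} and lie in $S(w^2/\sigma)$.
We multiply each of them by numbers whose product is $O(r^{-8})$, so they remain admissible.

\begin{lemma}\label{lem:friction}
We have $\nu AE\preceq-(1-C\sigma)\cV$, and $\|\alpha(D_b)\|^2\preceq\sigma\cV$ for each $b\in B$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:interp}, applied to $\xi_b$, gives
\[
 |\av{v_b\,Z\xi_b}|\le\sigma\|v_b\|^2+\sigma^{-1}\|Z\xi_b\|^2
 \preceq\sigma\|v_b\|^2+C\sigma^3\|\xi_b\|^2
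 \preceq C\sigma\|v_b\|^2 .
\]
With~\eqref{eq:AE}, this proves the first claim.

Let $Y\alpha$ and $Z\alpha$ denote the derivatives of the coefficients of $\alpha$.
Since $Z\in S(\sigma^3)$, we have $\Lie_A\alpha=Y\alpha+Z\alpha+O(\sigma^3|\alpha|)$.
Taking the centered part does not increase $\|\cdot\|$, and $\dd Q_b,\dd P_b\in S(1)$.
We combine~\eqref{eq:alpha} with Lemma~\ref{lem:interp}, applied to the coefficients of $\alpha$ and to $v_b$, and obtain
\begin{align*}
 \sigma^2\|\alpha\|^2\preceq\|Y\alpha\|^2
 &\preceq C\|Z\alpha\|^2+C\sigma^6\|\alpha\|^2+C\nu^{-2}\sum_b\bigl(\|v_b\|^2+\|Yv_b\|^2+\|Zv_b\|^2\bigr)\\
 &\preceq C\sigma^4\|\alpha\|^2+C\nu^{-2}\sigma^{-2}\cV .
\end{align*}
We absorb the first term on the left and get $\|\alpha\|^2\preceq C\nu^{-2}\sigma^{-4}\cV$.
The second claim follows from $|D_b|\le Cr^{-3}$ and~\eqref{eq:sizes}.
\end{proof}

We now define the potential of the patch.
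In the new coordinates, each smooth $G$ satisfies $Le^{\beta\lambda G}=\beta\lambda\,\Gamma(G)\,e^{\beta\lambda G}$, where
\[
 \Gamma(G)=\nu(\Psi^*X)G+\sum_b\gamma_bT_b\bigl(\lambda^{-1}D_b^2G+\beta(D_bG)^2\bigr).
\]

\begin{lemma}\label{lem:local}
There is a $G\in S(1)$ such that, on $\cD_{3/2}$,
\[
 G=\lambda^{-1}H\circ\Psi+\Delta-K+O(a^{-1/2})
 \qquad\text{and}\qquad
 \lambda\,\Gamma(G)\le-c\,\lambda^{-\kappa}.
\]
\end{lemma}

\begin{proof}
We take $G=E+u_1+u_2+H_0(I^*)-\omega\cdot I^*+\Delta$, with $u_1$ and $u_2$ as follows.

The term $u_1$ removes the centered part of the It\^o correction.
Apply Lemma~\ref{lem:solve} with $\cA=Z+(\nu\lambda)^{-1}\sum_b\gamma_bT_b(D_b^0)^2$.
It yields $u_1\in S(r^{-3}w/(\nu\lambda\sigma))\subseteq S(w/\lambda)$ with
\[
 \nu Au_1+\lambda^{-1}\sum_b\gamma_bT_b(D_b^0)^2u_1\equiv-\lambda^{-1}\sum_b\gamma_bT_b\,\widetilde{D_b^2E}.
\]
By Lemma~\ref{lem:noise}, $(D_b^2-(D_b^0)^2)u_1\in S(r^{-6}w^2/\lambda)$.
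Hence,
\begin{equation}\label{eq:u1}
 \nu Au_1+\lambda^{-1}\sum_b\gamma_bT_bD_b^2(E+u_1)
 =\lambda^{-1}\sum_b\gamma_bT_b\av{D_b^2E}+O(r^{-6}w^2/\lambda^2).
\end{equation}

The term $u_2$ handles the friction and the quadratic variation.
Fix $\delta>0$ with $(1+\delta)\beta T_{\max}\le1-2\delta$.
Let $C_\delta=3(1+1/\delta)$ and
\[
 g=\beta\sum_b\gamma_bT_b\bigl((1+\delta)v_b^2+C_\delta\,\alpha(D_b)^2\bigr)\in S(w^2).
\]
Lemma~\ref{lem:solve} with $\cA=Z$ gives $g\preceq\av g$.
By Lemma~\ref{lem:friction},
\[
 \nu AE+g\preceq-(1-C\sigma)\cV+(1-2\delta)\cV+C\sigma\cV\le-\delta\cV .
\]
Let $u$ be a corrector for this relation, and let $u_2=-u/\nu\in S(r^{-10}w^2/a)$.
Up to a negligible term,
\begin{equation}\label{eq:u2}
 \nu A(E+u_2)+g\le-\delta\cV .
\end{equation}
By~\eqref{eq:DE}, we also have
\begin{equation}\label{eq:QV}
 \beta\sum_b\gamma_bT_b(D_bG)^2\le g+C\sum_b\bigl((D_bu_1)^2+(D_bu_2)^2\bigr).
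\end{equation}
The remaining terms satisfy
\[
 (D_bu_1)^2=O\Bigl(\frac{w^2}{r^6\lambda^2}\Bigr),\qquad
 (D_bu_2)^2=O\Bigl(\frac{w^4}{r^{26}a^2}\Bigr),\qquad
 \lambda^{-1}D_b^2u_2=O\Bigl(\frac{w^2}{r^{16}a\lambda}\Bigr).
\]
We add~\eqref{eq:u1}, \eqref{eq:u2}, and~\eqref{eq:QV}, and use~\eqref{eq:sizes}.
For large $R$, this gives
\begin{equation}\label{eq:Gamma}
 \Gamma(G)\le-\delta\cV+\lambda^{-1}\sum_b\gamma_bT_b\av{D_b^2E}+Ca^{-1/2}(w^2/\lambda+w^4).
\end{equation}

Assume first that $\ell\ge1$.
Then $w^2\le(\nu\sigma)^{-4}\le\sigma^{-4}/\lambda$.
The last term in~\eqref{eq:Gamma} is therefore at most $Ca^{-1/2}\sigma^{-4\ell-4}\nu^{-4\ell}/\lambda=o(\nu^{-4\ell}/\lambda)$.
We discard $-\delta\cV\le0$ and apply Lemma~\ref{lem:noise}.
This gives
\[
 \lambda\,\Gamma(G)\le-c\,\nu^{-4\ell}\le-c\,\nu^{-4\rho}=-c\,\lambda^{-\kappa}.
\]

Assume next that $\ell=0$, so that $w=1$ and some bath $b$ is fast.
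Then $v_b=\omega_b\partial_{\theta_b}q_b+O(\varepsilon/\sigma)$.
Since $\omega_b^2I_b^{2/(s+1)}\ge c\sigma^4$, we have $\cV\ge c\sigma^4$.
The other terms in~\eqref{eq:Gamma} are $O(a^{-1/2})$.
Hence, $\lambda\,\Gamma(G)\le-c\lambda\sigma^4\le-1$.

Finally, $E+u_1+u_2=\omega\cdot I+O(a^{-1/2})$, so $G=H_0+\Delta-K+O(a^{-1/2})$.
As $\lambda^{-1}H\circ\Psi=H_0+O(a^{-1/2})$, the formula for $G$ follows.
\end{proof}

\section{Bounding the Energy}

We first combine the potentials of all patches.

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
For each scale, take the patches from Lemma~\ref{lem:cover}.
Let $\chi(x)\in[0,1]$ be a smooth cutoff in $S(1)$ that equals $1$ on $\cD_{1/2}$ and has compact support in $\cD_1$.
For a patch $\mathfrak p$, let
\[
 F_{\mathfrak p}=(\chi e^{\beta\lambda G})\circ\Psi^{-1},
\]
extended by zero and viewed as a function of the original variables.
On its support, $c\lambda\le H\le C\lambda$.
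So each state lies in the supports of patches of only boundedly many scales, and thus in at most $CH^C$ supports.
The sum $F=1+\sum_{\mathfrak p}F_{\mathfrak p}$ is locally finite and smooth.

We first bound $F$.
Doubling the scale divides the rescaled value of $H_0$ by $4^s$.
Hence, each state $z$ of sufficiently large energy has a scale with $1\le H_0(z)\le4^s$, and then a patch with $K(z)\le\Delta/2$.
By~\eqref{eq:Klower}, $z$ lies in $\cD_{1/4}$, so $z=\Psi(z')$ for some $z'\in\cD_{1/2}$.
Since $K(z')=K(z)+O(a^{-1/2})$, Lemma~\ref{lem:local} and~\eqref{eq:sizes} give $\lambda G(z')\ge H(z)$.
Thus, $F\ge e^{\beta H}$ outside a compact set.
In the other direction, $K\ge0$ and $\Delta\le a^{-\eta}$ give $F_{\mathfrak p}\le e^{(\beta+o(1))H}$, uniformly in $\mathfrak p$.
Together, $\ln F=(\beta+o(1))H$.

We now bound the drift.
By Lemma~\ref{lem:local}, the part of $LF_{\mathfrak p}$ in which $\chi$ is not differentiated is at most $-cH^{-\kappa}F_{\mathfrak p}$.
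The other terms are at most $a^Ce^{\beta\lambda G}$ and vanish outside $\cD_1\setminus\cD_{1/2}$.
On this set, \eqref{eq:Klower} gives $K\ge cr^{2s}\ge3\Delta$, and so
\[
 \lambda G\le H\circ\Psi-\lambda\Delta\le H\circ\Psi-\sqrt\lambda .
\]
Summing over the patches yields
\[
 LF\le-cH^{-\kappa}(F-1)+CH^Ce^{\beta H-c\sqrt H}.
\]
The last term is $o(H^{-\kappa}F)$ as $H\to\infty$, which proves the theorem.
\end{proof}

The existence theorem now follows by standard drift arguments.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F$ be as in Theorem~\ref{thm:potential}, and let $f=H^{-\kappa}F$.
Dynkin's formula, applied up to the exit times of compact sets, and monotone convergence give
\begin{equation}\label{eq:Dynkin}
 \frac1t\int_0^t\cP_uf(z)\,\dd u\le C\Bigl(1+\frac{F(z)}{t}\Bigr).
\end{equation}
The function $f$ has compact sublevel sets, so the averaged measures are tight.
Since the process is Feller, their limit points are steady states, by the Krylov--Bogoliubov theorem.

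Let $\pi$ be any steady state, and let $y>0$.
By invariance and~\eqref{eq:Dynkin},
\[
 \int\min\{f,y\}\,\dd\pi\le\int\min\{C(1+F/t),y\}\,\dd\pi .
\]
Letting first $t$ and then $y$ tend to infinity gives $\int f\,\dd\pi\le C$.
Each $\beta'<\beta$ satisfies $e^{\beta'H}\le Cf$, and $\beta<1/T_{\max}$ is arbitrary.
This proves the second claim.

The function $y\mapsto(\ln y)^{1+\kappa}$ is increasing and concave for large $y$.
For a sufficiently large constant $h$, we therefore have on $\{H\ge h\}$ that
\[
 L\bigl((\ln F)^{1+\kappa}\bigr)\le(1+\kappa)(\ln F)^\kappa\,\frac{LF}{F}\le-c .
\]
By Dynkin's formula, the expected time to reach $\{H\le h\}$ is at most $(\ln F(z))^{1+\kappa}/c\le CH(z)^{1+\kappa}$.
\end{proof}

For convergence, it remains to check the second condition of Theorem~\ref{thm:drift}.
Statements of this kind are known, see~\cite[Section~3]{CEHR18}.
We include a short proof by the usual comparison with equal temperatures.

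\begin{lemma}\label{lem:small}
If $B$ controls the graph, then the second condition of Theorem~\ref{thm:drift} holds.
\end{lemma}

\begin{proof}
Let $\cP_t^0$ belong to the same network with friction coefficients $\gamma_bT_b$ and all temperatures equal to $1$.
It has the same noise as the original process, and it preserves the probability measure $\mu$ with density proportional to $e^{-H}$.
The two drifts differ only in the directions of the noise, and neither process explodes.
By Girsanov's theorem and localization, $\cP_t(z,\cdot)$ and $\cP_t^0(z,\cdot)$ are equivalent.
For $t>0$, both have smooth densities.
By Scheff\'e's lemma, both are continuous in $z$ with respect to total variation.

Choose an open ball $O$ such that $\|\cP_1^0(y,\cdot)-\cP_1^0(y',\cdot)\|_{\TV}\le1$ for all $y,y'\in O$.
Consider the chain on pairs with kernel $\Pi=\cP_1^0\otimes\cP_1^0$.
Let $\mathcal C$ be the set of pairs from which this chain almost surely never visits $O\times O$, including at time zero.
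Then $\Pi\mathbf 1_{\mathcal C}\ge\mathbf 1_{\mathcal C}$.
Since $\mu\otimes\mu$ is invariant, equality holds almost everywhere.
The continuous function $\Pi\mathbf 1_{\mathcal C}$ thus takes only the values $0$ and $1$, so it is constant.
It vanishes almost everywhere on $O\times O$.
Hence, it is zero, and $\mathcal C$ is empty.

Consequently, each pair $(z,z')$ has a time $t$ at which both $\cP_t^0(z,\cdot)$ and $\cP_t^0(z',\cdot)$ charge $O$.
By the choice of $O$, the two laws at time $t+1$ are not mutually singular.
By equivalence, the same holds for $\cP_{t+1}$.
The open sets
\[
 \bigl\{(z,z')\colon\|\cP_t(z,\cdot)-\cP_t(z',\cdot)\|_{\TV}<2\bigr\},\qquad t>0,
\]
therefore cover all pairs, and they increase with $t$.
For compact $\mathcal K$, one of them contains $\mathcal K\times\mathcal K$.
The claim follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
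Let $F$ be given by Theorem~\ref{thm:potential} for the parameter $\beta/2$, so that $F\le Ce^{\beta H}$.
Choose a strictly concave increasing function $\varphi$ with $\varphi(0)=0$ that equals $c\,y/(\ln y)^\kappa$ for large $y$.
If $c$ is small enough, then $LF\le C-\varphi(F)$.
By Lemma~\ref{lem:small}, Theorem~\ref{thm:drift} applies, and the steady state $\pi$ is unique.
For large $y$, we have $\Phi(y)\le C(\ln y)^{1+\kappa}$.
Hence,
\[
 \|\cP_t(z,\cdot)-\cP_t(z',\cdot)\|_{\TV}\le C\bigl(e^{\beta H(z)}+e^{\beta H(z')}\bigr)\exp\bigl(-c\,t^{1/(1+\kappa)}\bigr).
\]
We integrate over $z'$ with respect to $\pi$ and use the second claim of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
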